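\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\cB}{{\mathscr B}}
\newcommand{\cD}{{\mathscr D}}
\newcommand{\cM}{{\mathscr M}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\inv}{{\mathrm{inv}}}
\newcommand{\ram}{{\mathrm{ram}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\large\textbf{MINIMAL RAMIFICATION FOR NILPOTENT GROUPS}\\
\textbf{OF ODD ORDER}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
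\end{center}

\begin{abstract}
We show that a nilpotent group of odd order, with $d$ generators and class $c\ge3$, is the Galois group of a tame extension of $\Q$ ramified at $d+O(c\log(cd))$ primes. If the primes dividing its order are large, $d+c-2$ primes suffice. At least $d$ primes are necessary, so the minimal ramification conjecture holds asymptotically for such groups of bounded class. The proof combines a construction of primes with prescribed multilinear linking data and a lemma on random colorings.
\end{abstract}

\section{Introduction}

In this paper we determine, up to a small additive error, how many primes must ramify in an extension of $\Q$ whose Galois group is a given nilpotent group of odd order and bounded class.

For a nontrivial finite group $G$, let $\ram(G)$ be the least number of places of $\Q$ that ramify in a Galois extension with group $G$, and let $d(G)$ be the least number of generators of $G$. Boston and Markin \cite{BM09} conjecture that $\ram(G)=\max\{1,d(G^{\mathrm{ab}})\}$. For nilpotent $G$ this reads
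\begin{equation}\label{conj}
\ram(G)=d(G),
\end{equation}
and is known as the minimal ramification problem. The inequality $\ram(G)\ge d(G)$ follows from the Kronecker--Weber theorem. The difficulty is the upper bound.

For an odd prime $\ell$, the method of Scholz and Reichardt realizes a group of order $\ell^n$ with at most $n$ ramified primes; see Chapter 2 of \cite{Ser92}. Let $G=\gamma_1G\supset\gamma_2G\supset\cdots$ be the lower central series. Plans \cite{Pla04} refined the method to show that a nilpotent group of odd order and class $c$ satisfies
\begin{equation}\label{plans}
\ram(G)\le d(G)+\sum_{2\le j\le c-1}d(\gamma_jG/\gamma_{j+1}G),
\end{equation}
which gives (\ref{conj}) for $c\le2$. See \cite{MU11} for other base fields. Kisilevsky and Sonn \cite{KS10} and Kisilevsky, Neftin and Sonn \cite{KNS10} proved (\ref{conj}) for semiabelian nilpotent groups, that is, for nilpotent quotients of iterated split extensions with abelian kernels. To our knowledge, (\ref{plans}) is the best published bound that applies to every nilpotent group of odd order.

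Our first main result replaces the sum in (\ref{plans}) by a term that is at most logarithmic in $d(G)$.

\begin{thm}\label{main}
Let $G$ be a nilpotent group of odd order and class $c\ge3$. Put $d=d(G)$, and let $\ell$ be the least prime dividing $|G|$. Then
\begin{equation}\label{bd1}
d\le\ram(G)\le\min\big\{(c-1)d,\ \ d+1+(c-3)\lceil\log_\ell(cd)\rceil\big\}.
\end{equation}
If $\ell\ge d+c-2$, then
\begin{equation}\label{bd2}
\ram(G)\le d+c-2.
\end{equation}
The extensions giving these bounds are tamely ramified.
\end{thm}

Thus $\ram(G)\sim d(G)$ as $d(G)\to\infty$ with the class bounded, and $\ram(G)$ is $d(G)$ or $d(G)+1$ in class $3$. To compare with (\ref{plans}), let $G$ be free on $d\ge2$ generators among groups of class $c\ge3$ and exponent a prime $\ell\ge d+c$. This group is not semiabelian. By Witt's formula, the right side of (\ref{plans}) is asymptotic to $d^{c-1}/(c-1)$ for fixed $c$, and is of order $2^c/c$ for $d=2$. Theorem \ref{main} gives $d+c-2$ and $c$, respectively.

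We in fact prescribe every inertia group. Let $Z(G)$ be the center of $G$, and define $Z_2(G)$ by $Z_2(G)/Z(G)=Z(G/Z(G))$. For $G$ of class $c\ge3$, consider the following condition on elements $g_1,\dots,g_t\in G$.

\begin{cond}\label{red}
The elements $g_1,\dots,g_t$ generate $G$. Whenever at most $c-2$ terms are deleted from this list, the images of the remaining terms generate $G/Z_2(G)$.
\end{cond}

Our second main result says that such a list is realized with no further ramification.

\begin{thm}\label{inertia}
Let $G$ be a nilpotent group of odd order and class $c\ge3$, and let $g_1,\dots,g_t$ satisfy Condition \ref{red}. Then there are distinct primes $q_1,\dots,q_t\equiv1\pmod{|G|}$, as large as we please, and a Galois extension of $\Q$ with group $G$, unramified outside $\{q_1,\dots,q_t\}$, in which $g_i$ generates an inertia group at $q_i$ for each $i$.
\end{thm}

\begin{cor}\label{exact}
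Let $G$ be a nilpotent group of odd order and class $c\ge3$. If $d(G)\ge(c-1)\,d(G/Z_2(G))$, then $\ram(G)=d(G)$.
\end{cor}

\begin{rem}
We do not prove the equality (\ref{conj}) in general; Section \ref{mot} explains why our method needs extra primes. We also do not treat groups of even order. Theorem \ref{pres} below fails for even $e$, already because of quadratic reciprocity.
\end{rem}

\subsection*{Outline of the method}

We write $x^h=h^{-1}xh$ and $[x,h]=x^{-1}x^h$. Let $e>1$ be odd and let $I$ be a finite set. Put $F=\prod_{p\mid e}F_p$, where $F_p$ is the free pro-$p$ group on $I$, and let $x_\alpha\in F$ ($\alpha\in I$) be the standard generators. Subgroups of profinite groups are understood to be closed. Let $R_0$ be the normal subgroup of $F$ generated by
\begin{equation*}
x_\beta^e\quad\text{and}\quad[x_\beta,x_\beta^h]\qquad(\beta\in I,\ h\in F),
\end{equation*}
and for $\alpha\in I$ let $R_\alpha$ be the normal subgroup generated by $R_0$ and $x_\alpha$. Roughly speaking, reduction modulo $R_\alpha$ discards the commutators that contain $x_\alpha$ or a repeated generator.

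For a finite set $S$ of primes, put $\Gamma_S=\prod_{p\mid e}\Gamma_S(p)$, where $\Gamma_S(p)$ is the Galois group of the maximal pro-$p$ extension of $\Q$ unramified outside $S$. We first show that the Frobenius elements in $\Gamma_S$ can be prescribed freely modulo the subgroups $R_\alpha$.

\begin{thm}\label{pres}
Let $w_\alpha\in F$ ($\alpha\in I$) be arbitrary. Then there are distinct primes $q_\alpha\equiv1\pmod e$, as large as we please, and elements $y_\alpha\in w_\alpha R_\alpha$ with the following property. For $S=\{q_\alpha:\alpha\in I\}$ there is a surjection $F\to\Gamma_S$ that sends each $x_\alpha$ to a generator of an inertia group at $q_\alpha$, and whose kernel is normally generated by the elements
\begin{equation}\label{rel}
y_\alpha x_\alpha y_\alpha^{-1}x_\alpha^{-q_\alpha}\qquad(\alpha\in I).
\end{equation}
\end{thm}

We apply Theorem \ref{pres} with many candidates for each of the $t$ primes in Theorem \ref{inertia}, and with random words $w_\alpha$. We have no control of $w_\alpha^{-1}y_\alpha$. However, an uncontrolled commutator of length $j$ in $y_\alpha$ involves at most $j$ primes, counting $q_\alpha$, while a controlled one involves $j+1$. A random function of $j+1$ variables cannot correlate with functions of fewer variables. This lets us select $t$ candidates for which the two contributions cancel, at all levels of the lower central series at once.

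Several ingredients have well-known origins. The quotient $F/R_0$ is a finite version of Milnor's reduced free group \cite{Mil54}, and Milnor invariants of primes were introduced by Morishita \cite{Mor02}. For prescribed linking numbers, which correspond to the terms of length one, see Labute \cite{Lab06}. The duality argument in Section \ref{arith} is of the kind used by Neukirch \cite{Neu79}. Selecting primes from a large supply in order to neutralize an uncontrolled invariant is an idea found in \cite{Neu79} and \cite{KLR05}, and grids of primes with generic multilinear symbols are central to the work of Smith \cite{Smi17}. The notion of pseudorandomness that we use is that of Babai, Nisan and Szegedy \cite{BNS92}.

\section{Motivation for Condition \ref{red}}\label{mot}

We describe the case $c=3$. Nothing in this section is used in the proofs.

Suppose that we send $t$ of the generators $x_\alpha$ to $g_1,\dots,g_t$ and the others to $1$. The elements (\ref{rel}) are killed if each of the $t$ corresponding words $y_\alpha$ is sent to an element commuting with the image of $x_\alpha$. Since $\gamma_3G$ is central, only the factors of $y_\alpha$ in the following table matter. Here $\alpha,\beta,\delta$ are distinct.

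\begin{center}
\begin{tabular}{|l|c|l|}
\hline
Factor of $y_\alpha$ & Number of primes involved & Exponent\\
\hline
$x_\alpha$ & $1$ & irrelevant\\
\hline
$x_\beta$ & $2$ & prescribed\\
\hline
$[x_\alpha,x_\beta]$ & $2$ & uncontrolled\\
\hline
$[x_\delta,x_\beta]$ & $3$ & prescribed\\
\hline
\end{tabular}
\end{center}

We take the exponents in the second row to be zero. If $t=d(G)$, a factor $[g_i,g_k]$ from the third row cannot in general be canceled by the fourth row. Now add one element $g_{d+1}=(g_1\cdots g_d)^{-1}$, so that Condition \ref{red} holds. Then
\begin{equation*}
[g_i,g_k]\equiv\prod_{m\ne i,k}[g_m,g_k]^{-1}\pmod{\gamma_3G},
\end{equation*}
and cancellation becomes possible. The exponents in the fourth row must be fixed before those in the third row are known. But the former are functions of three primes and the latter of two, so a random choice of the former succeeds for some selection of primes, whatever the latter turn out to be.

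\section{Commutators and random colorings}\label{comb}

This section contains three lemmas that involve no arithmetic. Their proofs follow the three statements.

For a sequence $\lambda=(\lambda_1,\dots,\lambda_j)$ in $I$, of length $|\lambda|=j\ge1$, we write
\begin{equation*}
x_\lambda=[x_{\lambda_1},\dots,x_{\lambda_j}]=[[x_{\lambda_1},\dots,x_{\lambda_{j-1}}],x_{\lambda_j}],
\end{equation*}
with $x_\lambda=x_{\lambda_1}$ if $j=1$. We call $\lambda$ \emph{$\alpha$-degenerate} if it contains $\alpha$ or has a repeated entry. Let $P$ be the largest quotient of $F$ of class at most $c$ in which every $x_\beta^e$ is trivial. It is finite, being nilpotent and generated by finitely many elements of finite order.

\begin{lem}\label{collect}
Let $\alpha\in I$. Order the $\alpha$-degenerate sequences $\lambda$ with $2\le|\lambda|\le c$ in any way in which the lengths do not decrease. Then the image in $P$ of any element of $R_\alpha$ can be written as
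\begin{equation*}
\Big(\prod_\lambda x_\lambda^{m(\lambda)}\Big)x_\alpha^{m}
\end{equation*}
with integers $m(\lambda)$ and $m$, the product being taken in the given order.
\end{lem}

Write $[t]=\{1,\dots,t\}$. For a sequence $\kappa$ in $[t]$, define $g_\kappa\in G$ in the same way as $x_\lambda$. For $i\in[t]$, let $\cM_i$ be the set of sequences $\kappa$ of distinct elements of $[t]\setminus\{i\}$ with $2\le|\kappa|\le c-1$. Put $G_j=(\gamma_jG)Z(G)$. Then $G_j/G_{j+1}$ is central in $G/G_{j+1}$, and $G_c=Z(G)$.

\begin{lem}\label{span}
Assume Condition \ref{red}. For $i\in[t]$ and $2\le j\le c-1$, the group $G_j/G_{j+1}$ is generated by the images of the $g_\kappa$ with $\kappa\in\cM_i$ and $|\kappa|=j$.
\end{lem}

In the next lemma $U$ and $W$ range over the nonempty subsets of $[t]$. For $a\in[n]^t$ we write $a_U\in[n]^U$ for its restriction to $U$.

\begin{lem}\label{color}
Let $t\ge1$, and let $\cA$ and $\cB$ be finite nonempty sets. There are an integer $n$ and maps $B_U:[n]^U\to\cB$ with the following property. Let $A_U:[n]^U\to\cA$ be arbitrary maps. Let $\rho_U:[n]^t\to\cB$ be maps such that $\rho_U(a)$ is determined by the values $A_W(a_W)$ and $B_W(a_W)$ with $|W|<|U|$. Then there is $a\in[n]^t$ such that
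\begin{equation*}
B_U(a_U)=\rho_U(a)\quad\text{for every }U.
\end{equation*}
\end{lem}

\vspace{3mm}
\noindent\textbf{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{collect}]
We work in $P$. Let $D_j$ be the subgroup generated by the $x_\lambda$ with $\lambda$ $\alpha$-degenerate and $|\lambda|\ge j$. We have
\begin{equation}\label{cj}
x_\lambda^{x_\beta}=x_\lambda\,x_{(\lambda,\beta)},
\end{equation}
and $(\lambda,\beta)$ is $\alpha$-degenerate if $\lambda$ is. Since $P$ is finite, it follows that $D_j$ is normal and that $D_j/D_{j+1}$ is central in $P/D_{j+1}$. Also $D_{c+1}=1$. Working successively modulo $D_3,D_4,\dots$, we can therefore write any element of $D_2$ as $\prod_\lambda x_\lambda^{m(\lambda)}$ in the given order. Moreover $D_1=D_2\langle x_\alpha\rangle$.

It remains to show that $D_1$ contains every $[x_\beta,x_\beta^h]$. By (\ref{cj}), the normal closure of $x_\beta$ is generated by the $x_\lambda$ with $\lambda_1=\beta$. For such $\lambda$, the sequence $(\lambda,\beta)$ has a repeated entry, so $[x_\lambda,x_\beta]\in D_1$. Hence $x_\beta$ commutes with all its conjugates modulo $D_1$.
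\end{proof}

\begin{proof}[Proof of Lemma \ref{span}]
The map $(u_1,\dots,u_j)\mapsto[u_1,\dots,u_j]$ from $G^j$ to $G_j/G_{j+1}$ is a homomorphism in each variable, and its values generate $G_j/G_{j+1}$. It is trivial if $u_1=u_2$. It is also trivial if some $u_r$ lies in $Z_2(G)$, since the commutator is then central.

Let $H$ be the subgroup generated by the elements in the statement. We claim that for $2\le r\le j$,
\begin{equation*}
[u_1,\dots,u_r,g_{k_{r+1}},\dots,g_{k_j}]\in H
\end{equation*}
whenever $u_1,\dots,u_r\in G$ and $i,k_{r+1},\dots,k_j$ are distinct. The set $\{i,k_{r+1},\dots,k_j\}$ has at most $j-1\le c-2$ elements, so the $g_k$ with $k$ outside it generate $G$ modulo $Z_2(G)$. If $r=2$, we expand $u_1$ and $u_2$ in these generators. Each resulting term is trivial or is one of the generators of $H$. If $r>2$, we expand $u_r$ in the same way and apply the claim for $r-1$. The case $r=j$ is the lemma.
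\end{proof}

\begin{proof}[Proof of Lemma \ref{color}]
Put $\eta=(2|\cA||\cB|)^{-2^t}$. Call $C\subset[n]^U$ a \emph{cylinder intersection} if $C=\bigcap_{k\in U}C_k$, where membership in $C_k$ does not depend on the $k$th coordinate. For large $n$ we can choose every $B_U$ so that
\begin{equation}\label{disc}
|\{v\in C:B_U(v)=b\}|\ge\frac{|C|}{|\cB|}-\eta n^{|U|}
\end{equation}
for all cylinder intersections $C$ and all $b\in\cB$. Indeed, choose the values of $B_U$ independently and uniformly. By Hoeffding's inequality, (\ref{disc}) fails for a given pair $(C,b)$ with probability at most $\exp(-2\eta^2n^{|U|})$, and there are at most $|\cB|\,2^{|U|n^{|U|-1}}$ pairs.

Now let the $A_U$ and $\rho_U$ be given. We start with $E=[n]^t$ and shrink $E$ in stages $r=1,\dots,t$. At the start of stage $r$, the set $E$ is defined by fixing the values of $A_W(a_W)$ and $B_W(a_W)$ for all $|W|<r$. Hence, for $|U|=r$, the map $\rho_U$ takes a constant value $b_U$ on $E$.

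We impose the conditions $B_U(a_U)=b_U$ with $|U|=r$ one at a time. When we reach $U$, each earlier condition depends only on $a_W$ for some $W$ that does not contain $U$. It is therefore independent of some coordinate in $U$. So if we fix the coordinates outside $U$, the corresponding fiber of $E$ is a cylinder intersection. Summing (\ref{disc}) over the fibers, we see that if $E$ has density $\delta$ in $[n]^t$, then the new set has density at least $\delta/|\cB|-\eta$. This is at least $\delta/(2|\cB|)$ provided that $\delta\ge2|\cB|\eta$. We finish the stage by restricting, for each $U$ of size $r$ in turn, to the most frequent value of $A_U(a_U)$. Each such step divides the density by at most $|\cA|$.

There are $2^t-1$ sets $U$. By induction the density never falls below $(2|\cA||\cB|)^{-(2^t-1)}\ge2|\cB|\eta$. Any element of the final set has the required property.
\end{proof}

\section{Proof of Theorem \ref{pres}}\label{arith}

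Write $\Gamma=\Gal(\overline{\Q}/\Q)$. A \emph{tame pair} at a prime $q$ is a pair $(\tau,\sigma)$ in a decomposition group at $q$, where $\tau$ lifts a generator of tame inertia and $\sigma$ lifts Frobenius. Homomorphisms from that decomposition group to a finite group of order prime to $q$ correspond to pairs of images satisfying $\sigma\tau\sigma^{-1}=\tau^q$.

We use two standard results. The first is Koch's presentation \cite[\S11.4]{Koc02}, applied for each $p\mid e$.

\begin{prop}\label{koch}
Let $S=\{q_\alpha:\alpha\in I\}$ consist of distinct primes congruent to $1$ modulo $e$, and let $(\tau_\alpha,\sigma_\alpha)$ be a tame pair at $q_\alpha$. The homomorphism $\pi:F\to\Gamma_S$ with $\pi(x_\alpha)=\tau_\alpha$ is surjective. If $\pi(y_\alpha)=\sigma_\alpha$ for all $\alpha$, then its kernel $R$ is normally generated by the elements (\ref{rel}).
\end{prop}

The choice of the lifts $y_\alpha$ is immaterial here, since another choice changes (\ref{rel}) by an element of $[R,F]$. The second result is Poitou--Tate duality, together with local duality; see \cite[\S7.2 and \S8.6]{NSW08}.

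\begin{prop}\label{pt}
Let $V$ be a finite $\Gamma$-module killed by $e$, and put $V^*=\Hom(V,\mu_e)$.

(1) The group of everywhere locally trivial classes in $H^2(\Q,V)$ is dual to the group of everywhere locally trivial classes in $H^1(\Q,V^*)$.

(2) Let $\Sigma$ be a finite set of places containing $\infty$, the primes dividing $e$, and the primes at which $V$ is ramified. The classes in $H^1(\Q,V)$ and in $H^1(\Q,V^*)$ that are unramified outside $\Sigma$ form finite groups. Their images in $\bigoplus_{v\in\Sigma}H^1(\Q_v,V)$ and $\bigoplus_{v\in\Sigma}H^1(\Q_v,V^*)$ are exact annihilators under the perfect pairing $\sum_v\inv_v(\,\cdot\cup\cdot\,)$.

(3) If $q\nmid e$ and $V$ is unramified at $q$, then the unramified subgroups of $H^1(\Q_q,V)$ and $H^1(\Q_q,V^*)$ are exact annihilators.
\end{prop}

In $F/R_0$ the normal closure of each $x_\alpha$ is abelian. So $F/R_0$ is nilpotent by Fitting's theorem, and hence finite. Let $M$ be its quotient by the relations $[x_\alpha,w_\alpha]=1$ ($\alpha\in I$), and let $N_\alpha$ be the normal closure of $x_\alpha$ in $M$. We first realize $M$ with one prime for each generator.

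\begin{prop}\label{real}
There are distinct primes $q_\alpha\equiv1\pmod e$, as large as we please, tame pairs $(\tau_\alpha,\sigma_\alpha)$ at $q_\alpha$, and a homomorphism $\varphi:\Gamma\to M$ unramified outside these primes, such that for all $\alpha$,
\begin{equation}\label{loc}
\varphi(\tau_\alpha)=x_\alpha,\qquad\varphi(\sigma_\alpha)\in w_\alpha N_\alpha.
\end{equation}
\end{prop}

\begin{proof}
Identify $I$ with $\{1,\dots,|I|\}$ and put $M_s=M/\prod_{\alpha>s}N_\alpha$. By induction on $s$ we construct $\varphi_s:\Gamma\to M_s$, unramified outside $q_1,\dots,q_s$, such that (\ref{loc}) holds in $M_s$ for $\alpha\le s$. Such a map is surjective. The group $M_0$ is trivial.

Suppose that $\varphi_{s-1}$ is given. Let $V$ be the kernel of $M_s\to M_{s-1}$. It is the image of $N_s$, so it is abelian and killed by $e$. It is a $\Gamma$-module through $\varphi_{s-1}$, and as such it is generated by $x_s$. Let $L$ be the field cut out by $\varphi_{s-1}$, and put $\Omega=L(\mu_e)$ and $\Gamma_\Omega=\Gal(\overline\Q/\Omega)$.

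\medskip
\emph{Step 1: a first lift.}
The field $L$ is Galois of odd degree, hence totally real. So complex conjugation is central in $\Gal(\Omega/\Q)$ and acts on $V^*$ as $-1$. As $|V^*|$ is odd, this gives $H^1(\Gal(\Omega/\Q),V^*)=0$. Therefore
\begin{equation}\label{inj}
H^1(\Q,V^*)\longrightarrow\Hom(\Gamma_\Omega,V^*)\quad\text{is injective.}
\end{equation}
By the Chebotarev density theorem, an everywhere locally trivial class in $H^1(\Q,V^*)$ is then zero. By Proposition \ref{pt}(1), the same holds in $H^2(\Q,V)$.

At each place $v$ we choose a local lift $\theta_v$ of $\varphi_{s-1}$ to $M_s$. For $v=q_\alpha$ with $\alpha<s$, write $\varphi_{s-1}(\sigma_\alpha)$ as the image of $w_\alpha\nu$ with $\nu\in N_\alpha$, and put $\theta_v(\tau_\alpha)=x_\alpha$ and $\theta_v(\sigma_\alpha)=w_\alpha\nu$. This is allowed because these two elements commute and $x_\alpha^{q_\alpha}=x_\alpha$. At every other finite place we take an unramified lift, and at $\infty$ the trivial one.

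The obstruction in $H^2(\Q,V)$ to lifting $\varphi_{s-1}$ is thus locally trivial, so there is a lift $\theta:\Gamma\to M_s$. Let $\Sigma$ consist of $\infty$, the primes dividing $e$, the primes $q_1,\dots,q_{s-1}$, and the primes at which $\theta$ is ramified. For $v\in\Sigma$ write $\theta_v=\xi_v\theta$, where $\xi_v$ is a local cocycle with values in $V$. Let $Y\subset H^1(\Q,V^*)$ be the finite group of classes unramified outside $\Sigma$, and define
\begin{equation*}
\Lambda:Y\to\tfrac1e\Z/\Z,\qquad\Lambda(z)=\sum_{v\in\Sigma}\inv_v(\xi_v\cup z).
\end{equation*}

\emph{Step 2: the new prime.}
Since $L$ is unramified at the primes dividing $e$, we have $L\cap\Q(\mu_e)=\Q$. Choose $\omega_0\in\Gamma$ that acts trivially on $\mu_e$ and satisfies $\varphi_{s-1}(\omega_0)=w_s$. Every $\omega\in\Gamma_\Omega\omega_0$ fixes both $\mu_e$ and $x_s\in V$. Hence, for a cocycle $z$ with values in $V^*$, the element $z(\omega)(x_s)\in\mu_e$ depends only on the class of $z$.

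We claim that the homomorphism
\begin{equation*}
\Gamma_\Omega\longrightarrow\Hom(Y,\mu_e),\qquad h\longmapsto\big(z\mapsto z(h)(x_s)\big)
\end{equation*}
is surjective. If not, some nonzero $z\in Y$ has $z(h)(x_s)=1$ for all $h\in\Gamma_\Omega$. The group $z(\Gamma_\Omega)$ is a $\Gamma$-submodule of $V^*$, and $x_s$ generates $V$, so $z(\Gamma_\Omega)$ is trivial. This contradicts (\ref{inj}).

Fix an isomorphism $\iota:\mu_e\to\frac1e\Z/\Z$. For $h\in\Gamma_\Omega$ we have $z(h\omega_0)=z(h)z(\omega_0)$. By the claim, there is $\omega\in\Gamma_\Omega\omega_0$ with
\begin{equation}\label{choice}
\iota\big(z(\omega)(x_s)\big)=-\Lambda(z)\qquad\text{for all }z\in Y.
\end{equation}
Let $\Omega'/\Omega$ be the extension cut out by the restrictions of the classes in $Y$; it is finite and Galois over $\Q$. By the Chebotarev density theorem there are arbitrarily large primes $q\notin\Sigma$ with a Frobenius lift $\sigma$ that agrees with $\omega$ on $\Omega'$. Fix such a prime. Then $q\equiv1\pmod e$ and $\varphi_{s-1}(\sigma)=w_s$, and (\ref{choice}) holds with $\sigma$ in place of $\omega$.

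Complete $\sigma$ to a tame pair $(\tau,\sigma)$, and let $\chi\in H^1(\Q_q,\Z/e\Z)$ be the character with $\chi(\tau)=1$ and $\chi(\sigma)=0$. Evaluation at $\sigma$ identifies the unramified subgroup of $H^1(\Q_q,\mu_e)$ with $\mu_e$. Since $\chi$ is totally ramified, Proposition \ref{pt}(3) shows that $\inv_q(\chi\cup\cdot\,)$ is an isomorphism from this subgroup to $\frac1e\Z/\Z$. By changing $\tau$ we can multiply $\chi$ by any unit of $\Z/e\Z$, so we may assume that this isomorphism is $\iota$.

The decomposition group at $q$ fixes $x_s$, so $\xi_q=x_s^{\chi}$ is a local cocycle with values in $V$. For $z\in Y$ we have
\begin{equation}\label{sumzero}
\inv_q(\xi_q\cup z)=\inv_q\big(\chi\cup z(\cdot)(x_s)\big)=\iota\big(z(\sigma)(x_s)\big)=-\Lambda(z).
\end{equation}

\emph{Step 3: the twist.}
We apply Proposition \ref{pt}(2) to $\Sigma\cup\{q\}$, and Proposition \ref{pt}(3) at $q$. They show that the annihilator of $Y$ in $\bigoplus_{v\in\Sigma\cup\{q\}}H^1(\Q_v,V)$ is the sum of two subgroups: the image of the global classes unramified outside $\Sigma\cup\{q\}$, and the unramified subgroup at $q$. By (\ref{sumzero}), the family $(\xi_v)_{v\in\Sigma\cup\{q\}}$ lies in this annihilator. So there is a global cocycle $\xi$, unramified outside $\Sigma\cup\{q\}$, that is cohomologous to $\xi_v$ at each $v\in\Sigma$ and satisfies $\xi(\tau)=x_s$.

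Put $\varphi_s=\xi\theta$ and $(q_s,\tau_s,\sigma_s)=(q,\tau,\sigma)$. At each $v\in\Sigma$, the map $\varphi_s$ is conjugate to $\theta_v$ by an element of $V$. Hence $\varphi_s$ is unramified outside $q_1,\dots,q_s$. Since $\theta$ is unramified at $q$, we have $\varphi_s(\tau_s)=x_s$, and also $\varphi_s(\sigma_s)\in w_sV$. This is (\ref{loc}) for $\alpha=s$. The image of $\varphi_s$ maps onto $M_{s-1}$ and contains $x_s$, so $\varphi_s$ is surjective. For each $\alpha<s$ we can therefore replace $(\tau_\alpha,\sigma_\alpha)$ by a conjugate pair for which (\ref{loc}) holds in $M_s$. This completes the induction.
\end{proof}

We now deduce Theorem \ref{pres}. Take the primes and tame pairs of Proposition \ref{real}, and let $\pi$, $R$ and $y_\alpha$ be as in Proposition \ref{koch}. Put $\overline F=F/R_0$. Let $\overline R$ be the image of $R$ in $\overline F$, and let $T$ be the kernel of $\overline F\to M$. The map $\varphi$ factors through $\Gamma_S$, and $\varphi\circ\pi$ is the natural map $F\to M$. Hence $\overline R\subset T$.

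By (\ref{loc}), in $\overline F$ we have $y_\alpha=w_\alpha\nu_\alpha u_\alpha$, with $\nu_\alpha$ in the normal closure of $x_\alpha$ and $u_\alpha\in T$. Here $\nu_\alpha$ commutes with $x_\alpha$, and $x_\alpha^{q_\alpha}=x_\alpha$. Therefore
\begin{equation*}
y_\alpha x_\alpha y_\alpha^{-1}x_\alpha^{-q_\alpha}\equiv w_\alpha x_\alpha w_\alpha^{-1}x_\alpha^{-1}\pmod{[T,\overline F]}.
\end{equation*}
The elements on the right normally generate $T$, so $T=\overline R\,[T,\overline F]$. As $\overline F$ is nilpotent, this forces $T=\overline R$. We may thus multiply each $y_\alpha$ by an element of $R$ so that $u_\alpha=1$. Then $y_\alpha\in w_\alpha R_\alpha$, and Proposition \ref{koch}, applied to these lifts, gives Theorem \ref{pres}. \qed

\section{Proof of Theorem \ref{inertia}}

Put $e=|G|$. Recall the sets $\cM_i$ and the groups $G_j$ from Section \ref{comb}. For $i\in[t]$, let $\cD_i$ be the set of sequences $\kappa$ in $[t]$ with $2\le|\kappa|\le c$ that contain $i$ or have a repeated entry. Let $U(i,\kappa)\subset[t]$ consist of $i$ and the entries of $\kappa$. The proof rests on the fact that
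\begin{equation}\label{arity}
|U(i,\kappa)|=|\kappa|+1\quad(\kappa\in\cM_i),\qquad\qquad|U(i,\kappa)|\le|\kappa|\quad(\kappa\in\cD_i).
\end{equation}
Fix an order on the sequences in $[t]$ in which the lengths do not decrease. All products over $\kappa$ are taken in this order.

\medskip
\emph{The words.}
Let $\cB$ be the set of families $(b_{i,\kappa})_{i\in[t],\,\kappa\in\cM_i}$ with entries in $\{0,\dots,e-1\}$. Define $\cA$ in the same way, with $\cD_i$ in place of $\cM_i$. Lemma \ref{color} provides $n$ and maps $B_U$. Put $I=[t]\times[n]$. For $\kappa=(k_1,\dots,k_j)$, and for $v\in[n]^U$ where $U$ contains the entries of $\kappa$, define a sequence in $I$ by
\begin{equation*}
\lambda(\kappa,v)=\big((k_1,v_{k_1}),\dots,(k_j,v_{k_j})\big).
\end{equation*}
For $\alpha=(i,r)\in I$ we set
\begin{equation*}
w_\alpha=\prod_{\kappa\in\cM_i}\ \prod_{\substack{v\in[n]^{U(i,\kappa)}\\ v_i=r}}x_{\lambda(\kappa,v)}^{\,B_{U(i,\kappa)}(v)_{i,\kappa}},
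\end{equation*}
with the inner product in any order. Theorem \ref{pres} gives primes $q_\alpha$ and elements $y_\alpha\in w_\alpha R_\alpha$.

Order the sequences in $I$ according to their sequences of first coordinates, breaking ties arbitrarily. By Lemma \ref{collect}, in $P$ we have
\begin{equation}\label{yform}
y_\alpha=w_\alpha\Big(\prod_\lambda x_\lambda^{m_\alpha(\lambda)}\Big)x_\alpha^{m_\alpha},
\end{equation}
where $\lambda$ runs in this order over the $\alpha$-degenerate sequences with $2\le|\lambda|\le c$. We fix one such expression for each $\alpha$.

\medskip
\emph{The candidates.}
For $a\in[n]^t$, define a surjection $\psi_a:F\to G$ by
\begin{equation*}
\psi_a(x_{(i,r)})=\begin{cases}g_i,&\text{if }r=a_i,\\ 1,&\text{otherwise.}\end{cases}
\end{equation*}
It factors through $P$. It sends $x_{\lambda(\kappa,a)}$ to $g_\kappa$, and it sends $x_\lambda$ to $1$ if $\lambda$ is not of the form $\lambda(\kappa,a)$. Let $\alpha=(i,a_i)$. For $2\le|\kappa|\le c$, the sequence $\lambda(\kappa,a)$ is $\alpha$-degenerate exactly when $\kappa\in\cD_i$. So (\ref{yform}) gives
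\begin{equation}\label{fi}
\psi_a(y_\alpha)=f_i(a)\,g_i^{m_\alpha},\qquad
f_i(a)=\prod_{\kappa\in\cM_i}g_\kappa^{\,b_{i,\kappa}(a)}\prod_{\kappa\in\cD_i}g_\kappa^{\,m_{i,\kappa}(a)}.
\end{equation}
Here $b_{i,\kappa}(a)$ is the $(i,\kappa)$ entry of $B_U(a_U)$ for $U=U(i,\kappa)$, and $m_{i,\kappa}(a)\in\{0,\dots,e-1\}$ is the residue of $m_\alpha(\lambda(\kappa,a))$. The number $m_{i,\kappa}(a)$ depends only on the restriction of $a$ to $U(i,\kappa)$. We may therefore define $A_U:[n]^U\to\cA$ by letting the $(i,\kappa)$ entry of $A_U(a_U)$ be $m_{i,\kappa}(a)$ if $U(i,\kappa)=U$, and $0$ otherwise.

\medskip
\emph{The selection.}
For $2\le j\le c-1$, let $f_{i,j}(a)$ be obtained from the product $f_i(a)$ by keeping only the factors with $\kappa\in\cM_i$, $|\kappa|<j$, and those with $\kappa\in\cD_i$, $|\kappa|\le j$. Since $G_j/G_{j+1}$ is central in $G/G_{j+1}$, we have
\begin{equation}\label{layer}
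f_i(a)\equiv f_{i,j}(a)\prod_{\kappa\in\cM_i,\ |\kappa|=j}g_\kappa^{\,b_{i,\kappa}(a)}\pmod{G_{j+1}}.
\end{equation}
By (\ref{arity}), the element $f_{i,j}(a)$ is determined by the values $A_W(a_W)$ and $B_W(a_W)$ with $|W|\le j$.

By Lemma \ref{span}, for each $u\in G_j$ we can fix exponents $b^*_{i,\kappa}(u)\in\{0,\dots,e-1\}$ such that
\begin{equation}\label{cancel}
u\prod_{\kappa\in\cM_i,\ |\kappa|=j}g_\kappa^{\,b^*_{i,\kappa}(u)}\in G_{j+1}.
\end{equation}
For $u\notin G_j$ we take these exponents to be $0$. Define $\rho_U(a)\in\cB$ by letting its $(i,\kappa)$ entry be $b^*_{i,\kappa}(f_{i,|\kappa|}(a))$ if $U(i,\kappa)=U$, and $0$ otherwise. In the first case $|\kappa|=|U|-1$, so the maps $\rho_U$ satisfy the hypothesis of Lemma \ref{color}. Hence there is $a\in[n]^t$ such that
\begin{equation}\label{match}
b_{i,\kappa}(a)=b^*_{i,\kappa}\big(f_{i,|\kappa|}(a)\big)\qquad\text{for all }i\in[t],\ \kappa\in\cM_i.
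\end{equation}

Fix this $a$. Clearly $f_i(a)\in G_2$. Suppose that $f_i(a)\in G_j$, where $2\le j\le c-1$. Then $f_{i,j}(a)\in G_j$ by (\ref{layer}), and so (\ref{layer}), (\ref{cancel}) and (\ref{match}) give $f_i(a)\in G_{j+1}$. By induction,
\begin{equation*}
f_i(a)\in G_c=Z(G)\qquad\text{for every }i\in[t].
\end{equation*}

Let $\alpha=(i,a_i)$. By (\ref{fi}), the element $\psi_a(y_\alpha)$ commutes with $g_i=\psi_a(x_\alpha)$. Also $g_i^{q_\alpha}=g_i$. So $\psi_a$ kills the element (\ref{rel}) for this $\alpha$. It does so for every other $\alpha\in I$ as well, because there $\psi_a(x_\alpha)=1$. By Theorem \ref{pres}, the map $\psi_a$ induces a surjection $\Gamma_S\to G$. In the resulting extension of $\Q$, the element $g_i$ generates an inertia group at $q_{(i,a_i)}$, and all other primes are unramified. Theorem \ref{inertia} follows. \qed

\section{Proof of Theorem \ref{main}}

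By Theorem \ref{inertia}, it is enough to find $g_1,\dots,g_t\in G$, for a value of $t$ within the stated bounds, such that any $t-(c-2)$ of them generate $G$. The extension obtained is tame, because the ramified primes do not divide $|G|$.

Taking $c-1$ copies of each element of a minimal generating set gives $t=(c-1)d$.

Next, let $r\ge1$ and $t=d+1+(c-3)r$, and assume that $t\le\ell^r$. For a prime $p$ dividing $|G|$, choose distinct elements $z_1,\dots,z_t\in\F_{p^r}$, and consider the BCH-type code
\begin{equation*}
C_p=\Big\{u\in\F_p^t:\ \sum_{k=1}^tu_k=0,\quad\sum_{k=1}^tu_kz_k^s=0\ \text{ for }1\le s\le c-3\Big\}.
\end{equation*}
Its dimension is at least $t-1-(c-3)r=d$. By the Vandermonde determinant, every nonzero vector in $C_p$ has at least $c-1$ nonzero coordinates. Form a $d\times t$ matrix whose rows are independent vectors in $C_p$. The rows remain independent when any $c-2$ columns are deleted, so any $t-(c-2)$ columns span $\F_p^d$.

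The Frattini quotient of $G$ is a quotient of $\prod_{p\mid|G|}\F_p^d$. The $k$th columns of our matrices together give an element of this product. Let $g_k\in G$ lift its image in the Frattini quotient. Then any $t-(c-2)$ of the $g_k$ generate $G$, and so $\ram(G)\le t$.

If $\ell\ge d+c-2$, we may take $r=1$, which gives (\ref{bd2}). In general, take $r=\lceil\log_\ell(cd)\rceil$. If the resulting $t$ is at least $(c-1)d$, the first construction already gives (\ref{bd1}). Otherwise $t<cd\le\ell^r$, and the second construction applies. This proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{exact}]
Take $c-1$ copies of each element of a minimal generating set of $G/Z_2(G)$, and add copies of the identity to obtain a list of length $d(G)$. Gasch\"utz's lemma \cite{Gas55} states that a generating list of a quotient of $G$, of length at least $d(G)$, lifts to a generating list of $G$. Such a lift satisfies Condition \ref{red}, so Theorem \ref{inertia} gives $\ram(G)\le d(G)$.
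\end{proof}

\end{document}
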